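\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,url}

\title[Robust Lagrangian tangency and universal dynamics]{Robust Lagrangian tangency, the Newhouse phenomenon, and universal dynamics for symplectic diffeomorphisms in higher dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 37C29, Secondary: 37J11, 37C20}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\diag}{diag}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{qtn}[thm]{Question}

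\begin{document}

\begin{abstract}
For every closed symplectic manifold of dimension at least four and every $2\le r\le\infty$, we prove that
\begin{enumerate}
\item there is a basic set whose stable and unstable manifolds share a tangent space $C^2$-robustly, and any such set is $C^r$-generically accumulated by totally elliptic periodic points;
\item a $C^r$-generic symplectic diffeomorphism with a totally elliptic periodic point is universal, and every map with such a point, or with such a tangency, is a $C^r$-limit of maps for which the tangency is robust.
\end{enumerate}
The first result reaches the codimension left open by Barrientos and Raibekas, and gives Duarte's conservative Newhouse phenomenon in all dimensions. The second extends theorems of Gonchenko, Shilnikov and Turaev, and of Gelfreich and Turaev, from surfaces to all dimensions. Robustness comes from Asaoka's stable intersection of two blenders.
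\end{abstract}

\maketitle

\section{Introduction}

\subsection{Blenders and their intersection}
A \emph{basic set} is a compact, locally maximal, topologically transitive hyperbolic set. Bonatti and D\'iaz \cite{BD96} discovered basic sets, called \emph{blenders}, whose stable sets robustly meet disks of unexpectedly small dimension. Barrientos and Raibekas \cite{BR17} placed a blender in the Grassmannian bundle. There an intersection records a common tangent plane as well as a common point, and they obtained robust homoclinic tangencies of large codimension.

Asaoka \cite{As22} observed that two blenders can share the work. If the weak directions of each one cover the strong directions of the other, then the stable set of one and the unstable set of the other intersect robustly. In this way he found $C^1$-stable intersections of Cantor sets, and robust tangencies of the largest codimension for general diffeomorphisms.

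We apply this idea to symplectic dynamics. The Newhouse phenomenon and its consequences are well understood for area-preserving maps of surfaces, and we establish them in every dimension. The next two subsections give the background and the statements. The last one outlines the proofs.

Throughout, $(M,\omega)$ is a closed symplectic manifold of dimension $2n\ge4$, and $\Symp^r(M)$ is the space of its $C^r$ symplectic diffeomorphisms, with $2\le r\le\infty$.

\subsection{Robust Lagrangian tangency and the Newhouse phenomenon}
Let $\Lambda$ be a basic set of $f\in\Symp^r(M)$, possibly a single periodic orbit. The stable and unstable manifolds of its points are Lagrangian. We say that $\Lambda$ has a \emph{Lagrangian tangency} at $z$ if there are $p,p'\in\Lambda$ with
\[
z\in W^u(p)\cap W^s(p'),\qquad T_zW^u(p)=T_zW^s(p').
\]
This is a homoclinic tangency of codimension $n$, the largest possible. It is \emph{$C^2$-robust} if the continuation $\Lambda_g$ has a Lagrangian tangency for every $g\in\Symp^2(M)$ that is $C^2$-close to $f$.

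On surfaces, robust tangencies were found by Newhouse \cite{Ne74,Ne79} and, in the area-preserving case, by Duarte \cite{Du99,Du08}. For $n\ge2$, Barrientos and Raibekas \cite{BR18} constructed symplectic maps with $C^2$-robust tangencies of each codimension up to $n-1$. The example of \cite{As22} has codimension $n$, but it is not symplectic. Non-robust Lagrangian tangencies are used in the $C^1$ theory of entropy \cite{BCF18,Ca19}. These works leave the following question open.

\begin{qtn}\label{q:tangency}
Can a Lagrangian tangency be robust when $n\ge2$?
\end{qtn}

\begin{thmA}
There is a $C^\infty$ Hamiltonian diffeomorphism of $M$ with a basic set that has a $C^2$-robust Lagrangian tangency.
\end{thmA}

A periodic point is \emph{totally elliptic} if its $2n$ multipliers are distinct, non-real, and of modulus one. Such a point persists under symplectic perturbations. In Duarte's open sets, the basic set is generically accumulated by elliptic points. In dimension four, Gonchenko, Turaev and Shilnikov \cite{GTS04} found elliptic orbits near a homoclinic tangency of a saddle-focus. In arbitrary dimension, $C^1$-perturbations create totally elliptic points in the absence of partial hyperbolicity \cite{SX06}, but those perturbations are not $C^2$-small. Our second result holds in every dimension and needs no assumption on the multipliers of the saddles.

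\begin{thmB}
Let $\cU$ be an open subset of $\Symp^r(M)$ on which a basic set has a continuation $\Lambda_g$. Suppose that $\Lambda_g$ has a Lagrangian tangency for every $g\in\cU$. Then, for $g$ in a residual subset of $\cU$, every point of $\Lambda_g$ is a limit of totally elliptic periodic points.
\end{thmB}

\subsection{Universal dynamics}
Let $\BB$ be the closed unit ball of $\RR^{2n}$, and let $\omega_0=\sum dx_j\wedge dy_j$. Let $\psi$ be a smooth embedding into $M$ of an open ball containing $\BB$, with $\psi^*\omega=c\,\omega_0$ for a constant $c>0$. Suppose that the sets $f^i(\psi(\BB))$, $0\le i<N$, are pairwise disjoint and that $f^N(\psi(\BB))$ lies in the image of $\psi$. Then we call $\psi^{-1}\circ f^N\circ\psi|_{\BB}$ a \emph{renormalization} of $f$.

A map $f\in\Symp^r(M)$ is \emph{universal} if the restriction to $\BB$ of every $C^\infty$ symplectic diffeomorphism of $\RR^{2n}$ is a $C^r$-limit of renormalizations of $f$. A \emph{periodic spot} is a non-empty open set on which some positive iterate of $f$ is the identity.

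Turaev \cite{Tu03} proved an approximation theorem for symplectic maps in all dimensions and applied it to universality for $n=1$. For $n=1$, universal maps are generic in the Newhouse domain \cite{GST07} and among maps with an elliptic point \cite{GT10}. Without a symplectic structure, universal dynamics is studied in \cite{Tu15,BGH,Mi24,MT26}. For conservative maps close to the identity in higher dimension, Fayad and Saprykina \cite{FS22} realize arbitrary dynamics by renormalization, with a smoothness bounded by the dimension. To our knowledge, the following question has remained open.

\begin{qtn}\label{q:universal}
Let $n\ge2$. Are universal maps $C^r$-generic among symplectic diffeomorphisms with a totally elliptic point? Are they generic where Lagrangian tangencies persist?
\end{qtn}

Both answers are affirmative, and the two settings turn out to coincide.

\begin{thmC}
The following five subsets of $\Symp^r(M)$ have the same closure $\mathcal N^r$:
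\begin{enumerate}
\item the maps with a $C^2$-robust Lagrangian tangency;
\item the maps with a Lagrangian tangency of a hyperbolic periodic orbit;
\item the maps with a totally elliptic periodic point;
\item the maps with a periodic spot;
\item the universal maps.
\end{enumerate}
Moreover, the universal maps are residual in $\mathcal N^r$.
\end{thmC}

In particular, every Lagrangian tangency can be $C^r$-approximated by robust ones. Combining Theorem C with the solution of Herman's conjecture by Berger and Turaev \cite{BT19}, we also obtain the following.

\begin{cor}\label{cor:entropy}
The maps whose Lyapunov exponents are all non-zero on a set of positive volume are dense in $\mathcal N^r$.
\end{cor}

The robust tangency produced by Theorem C belongs to a newly created basic set. We do not answer the following question.

\begin{qtn}
If a periodic orbit has a Lagrangian tangency, can the robust tangency be obtained for a basic set containing its continuation?
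\end{qtn}

\subsection{Outlines of proofs}
We lift a symplectic horseshoe with one strong and $n-1$ weak unstable directions to the bundle of Lagrangian planes. The lift is a blender whose stable set behaves like a submanifold of codimension $n+1$. A single unstable manifold lifts to dimension $n$, so it falls short by one. Following \cite{As22}, we use a second blender, for the inverse map, with a different strong direction. The two sets of $n+1$ constraints have exactly one matrix entry in common, and a cubic shear makes them independent.

Section \ref{sec:criterion} contains the version of Asaoka's intersection theorem that we need. We derive it by viewing the two blenders as one blender in the product space. Theorem A is proved in Section \ref{sec:tangency}.

In Section \ref{sec:elliptic} we close a homoclinic loop with a Lagrangian tangency into a periodic orbit. An explicit small shear makes its derivative conjugate to a unitary matrix, however unequal the expansion rates are. This yields Theorem B.

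In Section \ref{sec:universal} we pass from a totally elliptic point to a torus of periodic points, and then to a periodic spot by the Morse lemma. Inside the spot we realize compositions of H\'enon-like maps near a product of separatrix loops. One of the maps approximated in this way is the example of Theorem A, which closes the circle of implications in Theorem C.

\section{Stable intersection for a pair of blenders}\label{sec:criterion}

In this section and the next, $|\cdot|$ is the maximum norm and $Q^a(\rho)=[-\rho,\rho]^a$.

\subsection{Covering systems}
We write points of $\RR^a\times\RR^b$ as $(\zeta,v)$, and call $\zeta$ \emph{horizontal} and $v$ \emph{vertical}. A \emph{covering system} is a finite family of affine maps $F_i(\zeta,v)=(F_i^h(\zeta),F_i^v(v))$, together with closed boxes $Y_i\subset Q^a(2)$, such that
\begin{enumerate}
\item $F_i^h$ is $2$-Lipschitz and $F_i^h(Y_i)\subset\Int Q^a(2)$;
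\item $F_i^v$ is invertible, and its inverse is $\frac18$-Lipschitz and maps $Q^b(2)$ into $Q^b(1)$;
\item every subset of $Q^a(2)$ of diameter at most $\frac14$ lies in some $Y_i$.
\end{enumerate}
This is an affine form of the blending machines of \cite{As22}. Put $R_i=Y_i\times(F_i^v)^{-1}(Q^b(2))$. Given maps $\wt F_i:R_i\to\RR^a\times\RR^b$, let $W(\wt F)$ be the set of points $w_0$ for which there are sequences with $w_k\in R_{i_k}$ and $w_{k+1}=\wt F_{i_k}(w_k)$ for all $k\ge0$. A \emph{vertical disk} is the graph of a $\frac18$-Lipschitz map $Q^b(1)\to Q^a(2)$.

\begin{lemma}\label{lem:graph}
For each compact set $Y\subset\Int Q^a(2)$ there is $\epsilon>0$ with the following property. Suppose that $\alpha:Q^b(2)\to Y$ is $\frac1{16}$-Lipschitz, and that $e:Q^b(2)\to\RR^a\times\RR^b$ has supremum norm and Lipschitz constant at most $\epsilon$. Then the image of $u\mapsto(\alpha(u),u)+e(u)$ contains a vertical disk.
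\end{lemma}

\begin{proof}
Write $e=(e^h,e^v)$. For $v\in Q^b(1)$, the map $u\mapsto v-e^v(u)$ is a contraction of $Q^b(2)$. Its fixed point $u(v)$ is $(1-\epsilon)^{-1}$-Lipschitz in $v$. For small $\epsilon$, the map $v\mapsto(\alpha+e^h)(u(v))$ is $\frac18$-Lipschitz with values in $Q^a(2)$. Its graph is the required disk.
\end{proof}

The next statement is the usual covering argument for blenders; see \cite{BD96,BKR14}.

\begin{prop}\label{prop:blender}
If each $\wt F_i$ is sufficiently $C^1$-close to $F_i$ on $R_i$, then every vertical disk meets $W(\wt F)$.
\end{prop}

\begin{proof}
Let $\Delta$ be a vertical disk, the graph of $\phi$. The image of $\phi$ has diameter at most $\frac14$, so it lies in some $Y_i$. For $u\in Q^b(2)$, put $v=(F_i^v)^{-1}(u)$ and $\gamma(u)=(\phi(v),v)$. Then $\gamma$ is $\frac18$-Lipschitz with values in $\Delta\cap R_i$. Also $F_i(\gamma(u))=(\alpha(u),u)$, where $\alpha$ is $\frac1{32}$-Lipschitz with values in $F_i^h(Y_i)$.

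Apply Lemma \ref{lem:graph} with $e=(\wt F_i-F_i)\circ\gamma$. It shows that $\wt F_i(\Delta\cap R_i)$ contains a vertical disk, and the closeness required does not depend on $\Delta$. Repeating the step and pulling back gives a decreasing sequence of non-empty compact subsets of $\Delta$. Their intersection lies in $W(\wt F)$.
\end{proof}

\subsection{A criterion for two systems}

\begin{thm}[cf.\ \cite{As22}]\label{thm:intersection}
Let $F^-$ and $F^+$ be covering systems on $\RR^a\times\RR^b$. Let $\iota:Q^{2b}(2)\to\RR^a\times\RR^b$ be a $C^1$ map, and let $T$ be a $C^1$ map from a neighborhood of its image to $\RR^a\times\RR^b$. Suppose that the pair $(\iota(u),T(\iota(u)))$ has vertical coordinates $u$, and that its horizontal coordinates form a $\frac1{16}$-Lipschitz map $Q^{2b}(2)\to Q^{2a}(1)$.

Then, for all $\wt F^-,\wt F^+,\wt T$ sufficiently $C^1$-close to $F^-,F^+,T$, the image of $\iota$ contains a point $w\in W(\wt F^-)$ with $\wt T(w)\in W(\wt F^+)$.
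\end{thm}

\begin{proof}
Since we use the maximum norm, the maps $F_i^-\times F_j^+$ with the boxes $Y_i^-\times Y_j^+$ form a covering system on $\RR^{2a}\times\RR^{2b}$. By Lemma \ref{lem:graph}, the image of $u\mapsto(\iota(u),\wt T(\iota(u)))$ contains a vertical disk. By Proposition \ref{prop:blender}, this disk meets $W(\wt F^-\times\wt F^+)=W(\wt F^-)\times W(\wt F^+)$.
\end{proof}

\section{Robust Lagrangian tangency}\label{sec:tangency}

This section is devoted to the following local form of Theorem A.

\begin{thm}\label{thm:local}
There is a Hamiltonian diffeomorphism $f_*$ of $\RR^{2n}$, supported in $\Int\BB$, with a basic set $\Lambda\subset\Int\BB$ having the following property. For every symplectic embedding $g:\BB\to\RR^{2n}$ sufficiently $C^2$-close to $f_*$, the continuation $\Lambda_g$ has a Lagrangian tangency along an orbit contained in $\Int\BB$.
\end{thm}

Theorem A follows by rescaling $f_*$ into a Darboux ball of $M$ and extending it by the identity.

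\subsection{Lifts and pasting}
A Lagrangian plane transverse to the $y$-direction has the form $\{\dot y=S\dot x\}$ with $S$ symmetric. Thus $(x,y,S)$ are coordinates on an open subset of the bundle of Lagrangian planes. A symplectic map $g$ acts on this bundle by a map $\wh g$, its \emph{lift}. If two symplectic maps are $C^2$-close, then their lifts are $C^1$-close.

We use the classical principle of extension after restriction; see \cite{Sc05}.

\begin{lemma}\label{lem:paste}
Let $D_1,\dots,D_k$ be disjoint compact convex subsets of $\RR^{2n}$. Let $\varphi_j$ be smooth symplectic embeddings of neighborhoods of $D_j$, and suppose that the sets $\varphi_j(D_j)$ are disjoint. Then some compactly supported Hamiltonian diffeomorphism of $\RR^{2n}$ equals $\varphi_j$ near $D_j$ for every $j$.
\end{lemma}

\begin{proof}
Enlarge each $D_j$ slightly and pick $c_j\in D_j$. For $0<t\le1$, the embeddings $w\mapsto t^{-1}\varphi_j(c_j+t(w-c_j))$ are symplectic and have disjoint images. For small $t$ they are almost affine and their images are far apart. They can therefore be deformed to translations, keeping the images disjoint.

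The same applies to the inclusions of the $D_j$, and two families of translations with widely separated images can be joined to each other. Hence $(\varphi_j)$ is joined to the inclusions by a path of symplectic embeddings with disjoint images. Each $D_j$ is contractible, so this path is generated by a time-dependent Hamiltonian, which we cut off.
\end{proof}

\subsection{A symplectic horseshoe and its lift}
Write $x=(x',x_n)$ and $y=(y',y_n)$, and let $e_n$ be the last basis vector of $\RR^n$. Put $\kappa=6/5$ and $\sigma=1/(30n)$. Let $I$ index all pairs $(u_i,C_i)$, where $u_i\in\{\pm1\}^{n-1}$ and $C_i$ is a symmetric $n\times n$ matrix whose last row and column vanish and whose other entries are $\pm\sigma$. Then $|C_ix|\le|x|/30$.

Choose distinct numbers $p_i\in(\frac12,1)$. Choose $\mu\ge8$ so large that the intervals $[p_i-3/\mu,p_i+3/\mu]$ are disjoint and contained in $(\frac12,1)$. A number $\eta\in(0,\sigma)$ will be fixed in the next subsection. With $A=\diag(\kappa,\dots,\kappa,\mu)$, define
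\begin{gather*}
G_i(x,y)=\bigl(A^{-1}x+p_ie_n,\ A(y-C_ix-(u_i,\eta p_i))\bigr),\\
K_i=\{|x|\le3,\ |y'-(C_ix)'-u_i|\le10,\ |y_n-\eta p_i|\le3\eta/\mu\}.
\end{gather*}
Each $G_i$ is symplectic, because $A$ and $C_i$ are symmetric. We have
\[
G_i(K_i)=\{|x'|\le\tfrac52,\ |x_n-p_i|\le3/\mu,\ |y'|\le12,\ |y_n|\le3\eta\}.
\]
The sets $K_i$ are pairwise disjoint, and so are their images. The $x$-projection of $G_i(K_i)$ lies in the interior of that of $K_j$. The $y$-projection of $K_j$ lies in the interior of that of $G_i(K_i)$.

Let $(\dot x_1,\dot y_1)$ be the image of a vector $(\dot x,\dot y)$ under $DG_i$. If $|\dot x|\le|\dot y|$, then
\[
|\dot y_1|\ge\tfrac{29}{30}\kappa|\dot y|,\qquad |\dot x_1|\le\kappa^{-1}|\dot x|.
\]
If $|\dot y_1|\le|\dot x_1|$, then
\[
|\dot x|\ge\kappa|\dot x_1|,\qquad |\dot y|\le(\kappa^{-2}+\tfrac1{30})|\dot x|.
\]
Since $\frac{29}{30}\kappa>1$ and $\kappa^{-2}+\frac1{30}<1$, these are strict cone conditions.

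Put $K=\bigcup_iK_i$. The standard theory of horseshoes \cite{KH} now gives the following for every map that is $C^1$-close to $G_i$ on each $K_i$.
\begin{itemize}
\item[(H)] The maximal invariant set in $K$ is a horseshoe contained in $\Int K$. If the forward orbit of $z$ stays in $K$, then $z$ lies on the stable manifold of a point of this horseshoe. If, in addition, all forward images of an $n$-plane $\xi$ at $z$ lie in the cone $\{|\dot y|\le|\dot x|\}$, then $\xi$ is the tangent space of that manifold.
\end{itemize}
For the last assertion, note that the vectors of such a plane are contracted exponentially.

The lift of $G_i$ acts on planes by $S\mapsto A(S-C_i)A$. We use the horizontal and vertical coordinates
\[
\zeta=\bigl(x,\ y',\ (S_{jk}/\sigma)_{j\le k<n}\bigr),\qquad
v=(v_0,\dots,v_n)=\eta^{-1}(y_n,S_{1n},\dots,S_{nn}).
\]

\begin{lemma}\label{lem:lift}
In these coordinates, the lifts $F_i=\wh G_i$ form a covering system. Each element of $R_i$ is based at a point of $\Int K_i$ and lies in the cone $\{|\dot y|\le|\dot x|\}$.
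\end{lemma}

\begin{proof}
The vertical part is
\[
F_i^v(v)=(\mu(v_0-p_i),\ \kappa\mu v_1,\dots,\kappa\mu v_{n-1},\ \mu^2v_n),
\]
which satisfies condition (2). The horizontal part is given by
\[
x\mapsto A^{-1}x+p_ie_n,\quad y'\mapsto\kappa(y'-(C_ix)'-u_i),\quad
\frac{S_{jk}}\sigma\mapsto\kappa^2\Bigl(\frac{S_{jk}}\sigma-\frac{(C_i)_{jk}}\sigma\Bigr),
\]
and it is $2$-Lipschitz.

The index $i$ assigns a sign $s$ to each coordinate $t$ of $(y',(S_{jk}/\sigma))$, namely the corresponding entry of $u_i$ or $C_i/\sigma$. Define $Y_i$ by $|x|\le2$ and $-\frac14\le st\le2$ for each such coordinate. All choices of signs occur, so condition (3) holds. On $Y_i$ we have $|t-s|\le\frac54$. Condition (1) follows because $\kappa(\frac54+\frac1{15})<2$, $\frac54\kappa^2<2$, and $|A^{-1}x+p_ie_n|<2$.

On $R_i$ we have $|x|,|y'|\le2$ and $|y_n-\eta p_i|\le2\eta/\mu$, and the entries of $S$ are at most $2\sigma$ in absolute value. This gives the last assertion.
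\end{proof}

\subsection{A map connecting two horseshoes}
Let $\Pi$ exchange the first and last coordinates of $\RR^n$. Put $\Phi(x)=x_1^2x_n/2$, and define a symplectic map by
\[
T(x,y)=\bigl(\Pi x,\ \Pi(y+\nabla\Phi(x))\bigr).
\]
It is modeled on the quadratic connecting map of \cite{As22}. Put $J=Q^{2n}(\frac14)$, so that $T(J)\subset\{|x|\le\frac14\}$.

\begin{lemma}\label{lem:connect}
If $\eta$ is small, then there is a map $\iota$, with values in the planes based in $\Int J$, such that $\iota$ and $\wh T$ satisfy the hypothesis of Theorem \ref{thm:intersection}.
\end{lemma}

\begin{proof}
The lift of $T$ sends $S$ to $\Pi(S+D^2\Phi(x))\Pi$. Up to their order and the factor $\eta^{-1}$, the vertical coordinates of $\xi=(x,y,S)$ and of $\wh T(\xi)$ are therefore
\begin{gather*}
y_n,\quad S_{1n},\ \dots,\ S_{nn},\\
y_1+x_1x_n,\quad S_{11}+x_n,\quad S_{1j}\ \ (1<j<n),\quad S_{1n}+x_1.
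\end{gather*}
Let $E$ be the linear space of triples $(x,y,S)$ whose coordinates all vanish except $x_1$, $y_1$, $y_n$, and the entries in the first and last rows and columns of $S$. Its dimension is $3+(2n-1)=2n+2$. On $E$, the $2n+2$ functions above are linear and independent.

Hence there is a linear map $\ell:\RR^{2n+2}\to E$, independent of $\eta$, such that for $\iota(u)=\eta\,\ell(u)$ the pair $(\iota(u),\wh T(\iota(u)))$ has vertical coordinates $u$. Its horizontal coordinates are polynomials in $\eta u$ with no constant term, and their coefficients do not depend on $\eta$. So they are $O(\eta)$ in the $C^1$ norm on $Q^{2n+2}(2)$.
\end{proof}

We fix such an $\eta$.

\subsection{Construction of the example}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Fix one index $i$, and let $o=(x_o,y_o)$ be the fixed point of $G_i$. Then $x_o'=0$ and $y_o'=6u_i$. Put
\[
e^s=(-e_n,y_o),\qquad e^u=(x_o,(y_o',-\eta)).
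\]
The forward $G_i$-orbit of $e^s$ converges to $o$ inside $K_i$, and the backward $G_i$-orbit of $e^u$ converges to $o$ inside $G_i(K_i)$. The point $e^u$ is not in $K$. The point $e^s$ is not in $\{|x|\le\frac14\}$ or in any $G_j(K_j)$.

Take two translated copies of these data, far apart in $\RR^{2n}$, and label them $-$ and $+$. We prescribe $f_*$ as follows:
\begin{itemize}
\item $f_*=G_j$ on $K_j$ in the copy $+$, and $f_*=G_j^{-1}$ on $G_j(K_j)$ in the copy $-$, for all $j\in I$;
\item $f_*=T$ on $J$, as a map from the copy $-$ to the copy $+$;
\item on small balls, $f_*$ is affine and symplectic, and sends $(e^u)^+$ to $(e^u)^-$ and $(e^s)^-$ to $(e^s)^+$.
\end{itemize}
The last item creates heteroclinic orbits from $o^+$ to $o^-$ and from $o^-$ to $o^+$. We choose the linear parts so that both are transverse. The domains listed above are convex and pairwise disjoint, and their images are pairwise disjoint. By Lemma \ref{lem:paste}, the prescription extends to a compactly supported Hamiltonian diffeomorphism $f_*$.

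By (H), applied to $f_*$ in the copy $+$ and to $f_*^{-1}$ in the copy $-$, we get horseshoes $\Lambda^+$ and $\Lambda^-$. They are homoclinically related, so both are contained in one basic set $\Lambda$.

Let $g$ be symplectic and $C^2$-close to $f_*$. By Lemmas \ref{lem:lift} and \ref{lem:connect}, Theorem \ref{thm:intersection} applies to the following three maps: $\wh g^{-1}$ on the boxes $R_j$ of the copy $-$, $\wh g$ on those of the copy $+$, and $\wh g$ over $J$. It gives a Lagrangian plane $\xi$, based at a point $z$, such that
\[
\wh g^{-k}(\xi)\in\bigcup_jR_j^-\quad(k\ge0),\qquad
\wh g^{k}(\xi)\in\bigcup_jR_j^+\quad(k\ge1).
\]
By Lemma \ref{lem:lift} and (H), there are $p\in\Lambda_g^-$ and $p'\in\Lambda_g^+$ with $z\in W^u(p)\cap W^s(p')$ and
\[
T_zW^u(p)=\xi=T_zW^s(p').
\]
Thus $\Lambda_g$ has a Lagrangian tangency. All orbits involved stay in a fixed bounded region, and conjugation by a homothety moves this region and the support of $f_*$ into $\Int\BB$.
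\end{proof}

\section{Totally elliptic points near a Lagrangian tangency}\label{sec:elliptic}

In this section we prove Theorem B. We repeatedly use the following fact. In a Darboux ball, an affine symplectic map close to the identity agrees on the concentric ball of half the radius with a Hamiltonian diffeomorphism that is supported in the ball and is $C^\infty$-close to the identity. It is obtained by multiplying a small Hamiltonian of degree two by a fixed bump function.

\subsection{Tangency for a periodic orbit}

\begin{lemma}\label{lem:periodic}
Suppose that a basic set $\Lambda$ of $f\in\Symp^r(M)$ has a Lagrangian tangency, and let $O\subset\Lambda$ be a periodic orbit. Then $f$ is a $C^r$-limit of maps that agree with $f$ near $\Lambda$ and for which $O$ has a Lagrangian tangency.
\end{lemma}

\begin{proof}
Let $z$ be the point of tangency and $\xi$ the common plane. Then $z\notin\Lambda$, and the orbit of $z$ accumulates only on $\Lambda$. Choose a closed Darboux ball $B$ centered at $z$ that misses $\Lambda$ and the rest of this orbit.

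The set $W^u(O)\cap\Lambda$ is dense in $\Lambda$, and local unstable manifolds vary continuously in the $C^1$ topology. So there are points $z_k^-\in W^u(O)$ with $z_k^-\to z$ and $T_{z_k^-}W^u(O)\to\xi$, whose negative iterates avoid $B$. In the same way, there are points $z_k^+\in W^s(O)$ with $z_k^+\to z$ and $T_{z_k^+}W^s(O)\to\xi$, whose positive iterates avoid $B$.

Take Hamiltonian diffeomorphisms $\chi_k$, supported in $B$ and tending to the identity, that carry the first point and plane to the second. The maps $f\circ\chi_k$ have the required tangency.
\end{proof}

\subsection{A shear that makes the derivative elliptic}
For a symmetric matrix $H$ and an invertible matrix $b$, put
\[
U(H)=\begin{pmatrix}I&0\\H&I\end{pmatrix},\qquad
W(b)=\begin{pmatrix}0&b\\-(b^{-1})^T&0\end{pmatrix}.
\]
Here $\|\cdot\|$ is the Euclidean operator norm, and we identify the unitary group with the group of orthogonal symplectic matrices.

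\begin{lemma}\label{lem:shear}
For every invertible $b$, there is a symmetric $H$ with $\|H\|\le2\|b^{-1}\|$ such that $U(H)W(b)$ is symplectically conjugate to a unitary matrix.
\end{lemma}

\begin{proof}
Write $b=P\Sigma^{-1}Q^T$, where $P$ and $Q$ are orthogonal and $\Sigma$ is positive and diagonal. Let $t$ be the least diagonal entry of $\Sigma$. Put
\[
\Gamma=(\Sigma^2-t^2I)^{1/2},\quad X=Q\Gamma Q^T,\quad X'=P\Gamma P^T,\quad H=X+X'.
\]
Then $\|H\|\le2\|\Sigma\|=2\|b^{-1}\|$. The matrix $U(H)W(b)$ is conjugate to
\[
U(X')W(b)U(X)=\begin{pmatrix}bX&b\\X'bX-(b^{-1})^T&X'b\end{pmatrix}
=\begin{pmatrix}C&b\\-t^2b&C\end{pmatrix},
\]
where $C=P\Gamma\Sigma^{-1}Q^T$. Conjugation by $\diag(t^{1/2}I,t^{-1/2}I)$ replaces the off-diagonal blocks by $tb$ and $-tb$. Finally,
\[
C+\sqrt{-1}\,tb=P(\Gamma+\sqrt{-1}\,tI)\Sigma^{-1}Q^T
\]
is unitary, since $\Gamma^2+t^2I=\Sigma^2$.
\end{proof}

\begin{prop}\label{prop:elliptic}
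Suppose that a hyperbolic periodic orbit $O$ of $f\in\Symp^r(M)$ has a Lagrangian tangency, and let $\epsilon>0$. Then $f$ is a $C^r$-limit of maps with a totally elliptic periodic orbit that passes within $\epsilon$ of every point of $O$.
\end{prop}

\begin{proof}
Take Darboux coordinates centered at the point of tangency $z$, in which the common plane is $L=\{\dot y=0\}$. Let $B$ be a small closed ball around $z$ that misses $O$ and the rest of the orbit of $z$. The disk $\Delta=\{x=0\}\cap B$ is transverse at $z$ to both $W^s(O)$ and $W^u(O)$.

By the inclination lemma, there are points $z_k\in\Delta$ and times $N_k\to\infty$ such that $z_k\to z$ and $z_k'=f^{N_k}(z_k)\to z$. The intermediate iterates follow the homoclinic loop once and avoid $B$. Apart from a bounded number of them, they lie in a small neighborhood of $O$, and they come arbitrarily close to each point of $O$. Write
\[
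D_k=Df^{N_k}(z_k)=\begin{pmatrix}a_k&b_k\\c_k&d_k\end{pmatrix}.
\]
The cone estimates near $O$ show that $D_k$ sends $\{\dot x=0\}$ to a plane converging to $T_zW^u(O)=L$, and that its least expansion on $\{\dot x=0\}$ tends to infinity. They also show that $D_k^{-1}$ sends $\{\dot x=0\}$ to a plane converging to $T_zW^s(O)=L$. Thus $b_k$ is invertible for large $k$, and
\[
b_k^{-1}\to0,\qquad Z_k=d_kb_k^{-1}\to0,\qquad Z_k'=b_k^{-1}a_k\to0.
\]
Since $D_k$ is symplectic, $Z_k$ and $Z_k'$ are symmetric and $D_k=U(Z_k)W(b_k)U(Z_k')$.

Let $H_k$ be given by Lemma \ref{lem:shear} for $b_k$, and put $H_k'=H_k-Z_k-Z_k'$. Then $H_k'\to0$, and $U(H_k')D_k$ is conjugate to $U(H_k)W(b_k)$. Choose Hamiltonian diffeomorphisms $\chi_k$, supported in $B$ and tending to the identity in $C^\infty$, with
\[
\chi_k(w)=z_k+U(H_k')(w-z_k')\quad\text{near }z_k'.
\]
The point $z_k$ is periodic for $\chi_k\circ f$, and the derivative of the return map is symplectically conjugate to a unitary matrix. Unitary matrices with $2n$ distinct non-real eigenvalues on $\RR^{2n}$ are dense in the unitary group. So a further arbitrarily small perturbation makes $z_k$ totally elliptic.
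\end{proof}

\begin{proof}[Proof of Theorem B]
Let $\cU_\epsilon$ be the set of $g\in\cU$ with a totally elliptic periodic orbit whose open $\epsilon$-neighborhood contains $\Lambda_g$. This set is open. Given $g\in\cU$, choose a periodic orbit $O\subset\Lambda_g$ that is $\epsilon/3$-dense in $\Lambda_g$. Lemma \ref{lem:periodic}, Proposition \ref{prop:elliptic}, and the continuity of $\Lambda_g$ show that $g$ is in the closure of $\cU_\epsilon$. The residual set $\bigcap_{k\ge1}\cU_{1/k}$ has the required property.
\end{proof}

\section{Periodic spots and universal dynamics}\label{sec:universal}

In this section we prove Theorem C and Corollary \ref{cor:entropy}.

\subsection{From an elliptic point to a periodic spot}
The following proposition is due to Gelfreich and Turaev \cite{GT10} for $n=1$, where it is proved through homoclinic tangencies. We use instead a torus of periodic points, a device that appears in \cite{As17} for surfaces.

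\begin{prop}\label{prop:spot}
Every $f\in\Symp^r(M)$ with a totally elliptic periodic point is a $C^r$-limit of maps with a periodic spot.
\end{prop}

\begin{proof}
By Zehnder's smoothing theorem \cite{Ze77}, we may assume that $f$ is $C^\infty$. It then suffices to find a $C^s$-small smooth perturbation for each finite $s\ge3$. Let $q$ be the period of the point, and perturb $f$ so that the multipliers are non-resonant.

By the Birkhoff normal form, there are Darboux coordinates centered at the point in which $f^q=F_0\circ\Psi$. Here $F_0$ is the time-one map of a polynomial $h$ in the actions $I_j=(x_j^2+y_j^2)/2$, and $\Psi$ has the same $s$-jet at $0$ as the identity. Composing with the time-one map of a cut-off small multiple of $\sum I_j^2$, we may assume that $\det D^2h(0)\ne0$.

The generating function of $\Psi$, less that of the identity, is $O(|(x,y)|^{s+2})$. Cutting it off at radius $\rho$ gives a symplectic map $\Psi_\rho$ that equals $\Psi$ near $0$ and tends to the identity in $C^s$ as $\rho\to0$. Replacing $f$ by $f\circ\Psi_\rho^{-1}$, we may assume that $f^q=F_0$ near $0$.

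In action-angle coordinates, $F_0(\theta,I)=(\theta+\nabla h(I),I)$. Since $\nabla h$ is a local diffeomorphism, there is an arbitrarily small $I^0$ with positive entries such that $\nabla h(I^0)\in2\pi\mathbb Q^n$. Let $q'$ be the period of $w=(0,I^0)$ under $F_0$. Near $w$, the map $F_0^{q'}$ is the time-one map of
\[
k(I)=q'\bigl(h(I)-h(I^0)-\langle\nabla h(I^0),I-I^0\rangle\bigr).
\]
The function $k$ has a non-degenerate critical point at $I^0$. By the Morse lemma, there are local coordinates $J=J(I)$ with $k=\frac12\sum s_jJ_j^2$, where $s_j=\pm1$. Put $\phi=(DJ(I)^{-1})^T\theta$. Then $(\phi,J)$ are Darboux coordinates centered at $w$, and in them $F_0^{q'}$ is the linear map
\[
(\phi_j,J_j)\mapsto(\phi_j+s_jJ_j,\ J_j).
\]

For a large integer $l$, put $a=2-2\cos(2\pi/l)$. Let $\chi$ be a Hamiltonian diffeomorphism, supported in a fixed small ball around $w$, that equals $(\phi_j,J_j)\mapsto(\phi_j,J_j-s_ja\phi_j)$ near $w$. We can choose it to tend to the identity in $C^\infty$ as $l\to\infty$. Near $w$, the return map of $f\circ\chi$ is linear, and it consists of $2\times2$ blocks with determinant $1$ and trace $2\cos(2\pi/l)$. Its $l$-th iterate is the identity.
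\end{proof}

\subsection{Renormalizations of maps close to the identity}
We need the following approximation theorem.

\begin{thm}[Turaev \cite{Tu03}]\label{thm:Turaev}
On any compact set, every $C^\infty$ symplectic diffeomorphism of $\RR^{2n}$ can be approximated in the $C^\infty$ topology by iterates of maps $(x,y)\mapsto(y+c,-x+\nabla V(y))$, where $c\in\RR^n$ and $V$ is a polynomial.
\end{thm}

Put $\mathcal H_V(x,y)=(y,-x+\nabla V(y))$. Then $\mathcal H_0^3\circ\mathcal H_V(x,y)=(x-\nabla V(y),y)$. So translations in $x$, and hence all maps in Theorem \ref{thm:Turaev}, are compositions of maps $\mathcal H_V$. In the linear symplectic coordinates $(q,p)=(y,y-x)$, the maps $\mathcal H_V$ are exactly the maps
\[
\mathcal S_V(q,p)=\bigl(q+p+\nabla V(q),\ p+\nabla V(q)\bigr),
\]
with $V$ changed by a quadratic term.

The idea of obtaining such maps by rescaling near a homoclinic loop comes from \cite{Tu03,GST07,Tu15}. We use a product of $n$ planar loops.

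\begin{prop}\label{prop:realize}
Let $G$ be a $C^\infty$ symplectic diffeomorphism of $\RR^{2n}$, let $B\subset\RR^{2n}$ be an open ball, and let $s\ge1$ and $\epsilon>0$. Then there is a smooth Hamiltonian diffeomorphism $g$, supported in $B$ and $\epsilon$-close to the identity in $C^s$, with a renormalization in $B$ that is $\epsilon$-close to $G|_\BB$ in $C^s$.
\end{prop}

\begin{proof}
By conjugating with a translation and a homothety, we may take $B$ to be a fixed large ball. By Theorem \ref{thm:Turaev} and the remarks after it, it suffices to approximate
\[
\mathcal S_{V_{m-1}}\circ\dots\circ\mathcal S_{V_0},\qquad m\ge2,
\]
on the ellipsoid $\BB'$ that represents $\BB$ in the coordinates $(q,p)$.

Take a compactly supported smooth function $h$ on $\RR^2$ that equals $xy$ near the origin and has a homoclinic loop joining the positive $x$-axis to the positive $y$-axis. Near a point of the loop, there are symplectic flow-box coordinates $(\tau,E)$ with $|\tau|<1$ and $|E|<E_1$, in which $h=E$ and $\dot\tau=1$. For $0<E<E_1$, the orbit of $(0,E)$ is periodic and crosses the flow box once per period. Its period is
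\[
P(E)=-\log E+P_*(E),
\]
where $P_*$ is smooth at $0$. We extend $\tau$ along these orbits as a coordinate modulo $P(E)$.

Cut off the Hamiltonian $\sum_jh(x_j,y_j)$ outside a large polydisk in $B$, and let $g_0$ be its time-$\delta$ map. Fix $\delta<\frac12$ so small that $g_0$ is $\epsilon/2$-close to the identity in $C^s$. From now on, $(\tau,E)\in\RR^n\times\RR^n$ are the product coordinates and $\mathbf1=(1,\dots,1)$.

For each large integer $N$, let $E_0>0$ be the small solution of $P(E_0)=(N-\frac1m)\delta$. Then $E_0\to0$ as $N\to\infty$. For $\rho>0$ and $0\le k\le m$, define
\[
\psi_k(q,p)=\Bigl(\frac{k\delta}m\mathbf1+\rho q,\ E_0(\mathbf1+\rho p)\Bigr).
\]
These maps multiply the symplectic form by $\rho^2E_0$, and $\psi_m=g_0\circ\psi_0$. We have $\psi_{k+1}^{-1}\circ g_0^N\circ\psi_k(q,p)=(\bar q,p)$, where
\begin{equation}\label{eq:twist}
\bar q_j=q_j+\frac{P(E_0)-P(E_0(1+\rho p_j))}\rho
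=q_j+\frac{\log(1+\rho p_j)}\rho+O(E_0).
\end{equation}
The error estimate holds in $C^s$ on any fixed compact set, for each fixed small $\rho$. Hence \eqref{eq:twist} is as close to $q_j+p_j$ as we wish if we first take $\rho$ small and then take $N$ large.

For $0\le k<m$, fix a bump function $\beta_k$ in the product flow box. We require that it is supported in $\{|\tau_1-k\delta/m|<\delta/2m\}$ and equals $1$ near $(\frac{k\delta}m\mathbf1,0)$. Let $\chi_k$ be the time-one map of the Hamiltonian
\[
-\rho^2E_0\,\beta_k(\tau,E)\,V_k\Bigl(\frac{\tau-\frac{k\delta}m\mathbf1}\rho\Bigr).
\]
For fixed $\rho$, the map $\chi_k$ tends to the identity in $C^\infty$ as $N\to\infty$. On any fixed compact set, for small $\rho$ and large $N$,
\begin{equation}\label{eq:kick}
\psi_k^{-1}\circ\chi_k\circ\psi_k(q,p)=(q,\ p+\nabla V_k(q)).
\end{equation}
Put $g=g_0\circ\chi_0\circ\dots\circ\chi_{m-1}$.

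The point $\psi_0(0)$ has period $mN-1$ under $g_0$. Along its orbit, $\tau_1$ takes each of the values $j\delta/m$, $0\le j<mN-1$, exactly once, and it equals $k\delta/m$ at time $kN$ for $0\le k<m$. Represent $\tau_1$ in the interval of length $P$ that starts at $-\delta/2m$, where $P$ is the period of the orbit in the first factor. By \eqref{eq:twist}, \eqref{eq:kick} and induction on $k$, the $\tau_1$-coordinates of $g^i(\psi_0(\BB'))$ stay within $O(\rho)$ of that of $g_0^i(\psi_0(0))$ for $0\le i<mN-1$. The constant does not depend on large $N$.

For small $\rho$, these $mN-1$ sets are therefore pairwise disjoint, and they meet the support of $\chi_k$ only at time $kN$. It follows that
\[
\psi_0^{-1}\circ g^{mN-1}\circ\psi_0\big|_{\BB'}
\]
is the composition, over $k=0,\dots,m-1$, of the map \eqref{eq:kick} followed by the map \eqref{eq:twist}. In the last round, $N-1$ iterates suffice because $\psi_m=g_0\circ\psi_0$. This composition is as close to $\mathcal S_{V_{m-1}}\circ\dots\circ\mathcal S_{V_0}$ in $C^s$ as we wish, for $\rho$ small and then $N$ large. Taking $N$ large also makes $g$ $\epsilon$-close to the identity.
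\end{proof}

\subsection{The common closure}
Suppose that $f$ has a periodic spot. Let $q$ be the least positive integer for which the fixed point set of $f^q$ has interior. This interior contains a point of exact period $q$. So there is a Darboux ball $B$ on which $f^q$ is the identity and for which $B,f(B),\dots,f^{q-1}(B)$ are pairwise disjoint. For every $g$ supported in $B$,
\begin{equation}\label{eq:spot}
(f\circ g)^q=g\quad\text{on }B.
\end{equation}
In particular, every renormalization of $g$ in $B$ is a renormalization of $f\circ g$.

\begin{proof}[Proof of Theorem C]
Let $\mathcal A_1,\dots,\mathcal A_5$ be the five sets in the statement. Lemma \ref{lem:periodic} and Propositions \ref{prop:elliptic} and \ref{prop:spot} give
\[
\overline{\mathcal A_1}\subset\overline{\mathcal A_2}\subset\overline{\mathcal A_3}\subset\overline{\mathcal A_4}.
\]
For a smooth symplectic diffeomorphism $G$ of $\RR^{2n}$, a finite $s\le r$, and $\epsilon>0$, let $\mathcal V(G,s,\epsilon)$ be the set of maps with a renormalization at $C^s$-distance less than $\epsilon$ from $G|_\BB$. This set is open. By Proposition \ref{prop:realize} and \eqref{eq:spot}, its closure contains $\mathcal A_4$.

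Let $f_*$ be the map of Theorem \ref{thm:local}. For small $\epsilon$ we have $\mathcal V(f_*,2,\epsilon)\subset\mathcal A_1$. Indeed, the renormalization has a basic set with a $C^2$-robust Lagrangian tangency. Since the iterates of $\psi(\BB)$ before the return are disjoint, the orbit of this set is a basic set of the original map. Hence $\mathcal A_4\subset\overline{\mathcal A_1}$, and the first four sets have the same closure $\mathcal N^r$. The same inclusion shows that $\mathcal A_5\subset\mathcal A_1$.

The set $\mathcal A_3$ is open in $\Symp^r(M)$ and dense in $\mathcal N^r$. So each $\mathcal V(G,s,\epsilon)\cap\mathcal A_3$ is open and dense in $\mathcal N^r$. Intersect these sets over a countable $C^\infty$-dense family of restrictions $G|_\BB$, all finite $s\le r$, and $\epsilon=1/k$. We obtain a residual subset of $\mathcal N^r$ that consists of universal maps. By Baire's theorem it is dense, so $\overline{\mathcal A_5}=\mathcal N^r$.
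\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:entropy}]
By Theorem C, it suffices to approximate a map $f$ with a periodic spot. Berger and Turaev \cite{BT19} proved that the identity of the closed disk is a $C^\infty$-limit of area-preserving diffeomorphisms with positive metric entropy. Such a map has two non-zero Lyapunov exponents on a set of positive area.

Extend its generating function to obtain a compactly supported Hamiltonian diffeomorphism of the plane that is close to the identity. Take the product of $n$ copies, cut off the sum of their Hamiltonians outside a large polydisk, and rescale the result into the ball $B$. This gives a map $g$, supported in $B$ and arbitrarily close to the identity, whose exponents are all non-zero on a set of positive volume. By \eqref{eq:spot}, the map $f\circ g$ has the same property.
\end{proof}

\end{document}
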